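\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\BZ}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\Av}{\mathsf A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Many-Body Velocity Averaging\\ and the Derivation of the Uehling--Uhlenbeck Equation}
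\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the spatially inhomogeneous Boltzmann equation for fermions (the Uehling--Uhlenbeck equation) from the Schr\"odinger equation for $N\sim\hbar^{-d}$ lattice fermions with a pair interaction, in the weak coupling limit and in dimension $d\ge3$, after perturbing the kinetic energy by a noise of vanishing amplitude. The noise has only $d(d+1)$ real components, is the same at all sites, conserves every momentum occupation number, and keeps pure states pure. Convergence holds on every bounded time interval and for every family of initial states having a macroscopic profile, with no assumption on their microscopic correlations. Without noise, this statement is false. The proof rests on two estimates valid for arbitrary $N$-fermion initial states, pure states included. The first is a semiclassical velocity averaging lemma. The second shows that Wick's rule, the quantum form of molecular chaos, holds locally on average in time.
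\end{abstract}

\section{Introduction}

Velocity averaging \cite{Ag,GLPS} owes its place in kinetic theory to nonlinear problems. A collision integral multiplies values of the distribution function taken at the same position, and is therefore not weakly continuous. But it also integrates in the velocity, and free transport makes such integrals strongly compact. This is one of the foundations of the DiPerna--Lions theory of the Boltzmann equation \cite{DPL}.

Golse and M\"oller \cite{GM} asked whether this mechanism is present in quantum dynamics, uniformly in the Planck constant. They proved that it is for one-particle density operators with Hilbert--Schmidt norm of order $\hbar^{d/2}$ in a Lipschitz potential, and they exhibited an obstruction for one-particle pure states. See also \cite{GMM}, and \cite{GM2} for electromagnetic fields. These works deal with collisionless models. Collisions come from the $N$-body Schr\"odinger equation, where the state may well be pure, and where the force acting on a particle varies on the scale $\hbar$.

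\smallskip
The standard model for collisions consists of $N\sim\hbar^{-d}$ fermions on a lattice of mesh $\hbar$, with dispersion relation $\ep(p)=\sum_i(1-\cos p_i)$ and pair potential $\sqrt\hbar\,w(\cdot/\hbar)$. Their phase space density $f(t,X,p)$ is expected to obey, as $\hbar\to0$, the equation of Nordheim \cite{No} and of Uehling and Uhlenbeck \cite{UU}:
\begin{equation}\label{UU}
\begin{gathered}
(\partial_t+\nabla\ep(p)\cdot\nabla_X)f=\cC[f],\\
\cC[f](p_1)=\pi\iint|\hat w(p_1-p_3)-\hat w(p_1-p_4)|^2\,\delta(\ep_1+\ep_2-\ep_3-\ep_4)\,\cG[f]\,dp_2dp_3,\\
\cG[f]=f_3f_4(1-f_1)(1-f_2)-f_1f_2(1-f_3)(1-f_4).
\end{gathered}
\end{equation}
Here $p_4=p_1+p_2-p_3$, and an index $i$ denotes evaluation at $p_i$.

The derivation of \eqref{UU} is an old problem. The perturbation series has been studied in \cite{Hu,HL,BCEP,LS}, without a proof of its convergence on kinetic times. Erd\H os, Salmhofer and Yau \cite{ESY} obtained the homogeneous equation from the assumption that the state keeps satisfying Wick's rule, which they call restricted quasifreeness. Kinetic equations have been derived from deterministic dynamics for classical waves \cite{DH} and hard spheres \cite{DHM}, starting from specific random data. Another approach goes back to Olla, Varadhan and Yau \cite{OVY}: one adds to the Hamiltonian dynamics a noise which leaves no trace in the limit. Noise has been used for wave kinetic equations in \cite{ST,HRST}. Closest in spirit to our argument is the work of Rezakhanlou \cite{Re}, who used a microscopic form of velocity averaging for classical particles with stochastic collisions.

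\smallskip
The present paper derives \eqref{UU} with a noise of vanishing amplitude. We leave the interaction unchanged, and replace the dispersion relation by
\[
\ep(p)+\nu\,\dot\beta(t)\cdot e(p),\qquad\hbar^\gamma\le\nu\to0,
\]
where $\gamma=\gamma(d)>0$, the vector $e(p)$ consists of $d(d+1)$ fixed hopping terms, and $\beta$ is a Cauchy process. The evolution is unitary for each realization of $\beta$, and the number of components of the noise does not grow with $N$. Our main result, Theorem \ref{T-main}, states that \emph{if the initial states have a macroscopic profile $f^{in}$, then at all later times the states have as their profile the solution of \eqref{UU} with initial data $f^{in}$.} Every measurable $0\le f^{in}\le1$ is allowed, and the initial states need not be mixed or close to quasifree. We are not aware of an earlier unconditional derivation of the inhomogeneous equation \eqref{UU} from a unitary many-body dynamics, even for short times. We do not solve the problem with $\nu=0$, for which some assumption on the initial correlations is necessary (Remark \ref{R-rev}).

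Section \ref{S-prel} describes the model, and section \ref{S-coll} collects the properties of $\cC$ that we need. In section \ref{S-VA} we prove a first averaging estimate, in which the Pauli principle takes the place of the Hilbert--Schmidt bound of \cite{GM}. This estimate is used in section \ref{S-Wick} to prove Wick's rule (Theorem \ref{T-Wick}). Section \ref{S-FGR} extracts the collision integral from the interaction, and deduces velocity averaging at all scales between $\hbar$ and $1$ (Theorem \ref{T-VA}). Theorems \ref{T-Wick} and \ref{T-VA} play the roles of the one-block and two-block estimates in the theory of hydrodynamic limits \cite{GPV}. They lead to Theorem \ref{T-main} in section \ref{S-main}.

\section{Preliminaries}\label{S-prel}

Let $d\ge3$ and $L\ge3$ be integers, and set
\[
\hbar:=1/L,\qquad\lambda:=\sqrt\hbar,\qquad\Lambda:=(\Z/L\Z)^d.
\]
Macroscopic positions $X=\hbar x$ belong to $\T^d=(\R/\Z)^d$. Momenta belong to $\BZ=(\R/2\pi\Z)^d$, endowed with the normalized Lebesgue measure $dp$, and $|p|$ is the distance to $0$ in $\BZ$. We write $\Lambda^*=\frac{2\pi}L\Lambda\subset\BZ$ and $\hat\chi(\zeta)=\sum_x\chi(x)e^{-i\zeta\cdot x}$. We fix a time $T>0$ and a real, even, rapidly decreasing function $w$ on $\Z^d$. Constants $C,c>0$ may depend on $d,w,T$ and on the degrees of the polynomials defined below, but never on $L$, $\nu$ or the initial state. Those which appear as exponents depend only on $d$ and on these degrees.

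Let $a_x=L^{-d/2}\sum_{p\in\Lambda^*}e^{ip\cdot x}\hat a_p$ be the annihilation operators on the fermionic Fock space over $\ell^2(\Lambda)$, which has finite dimension. Set
\[
N[g]:=\sum_{p\in\Lambda^*}g(p)\hat a_p^*\hat a_p,\qquad
H_I:=\tfrac12\sum_{x\in\Lambda,\,z\in\Z^d}w(z)a_x^*a_{x+z}^*a_{x+z}a_x,
\]
and $\cL_IA:=i[H_I,A]$. For a real function $\Theta$ on $\BZ$, let $\alpha_\Theta A:=e^{iN[\Theta]}Ae^{-iN[\Theta]}$.

Let $\mathcal Z\subset\Z^d$ consist of the basis vectors $\mathbf e_i$ and of the sums $\mathbf e_i+\mathbf e_j$ with $i<j$. We regard $e(p):=(e^{ip\cdot z})_{z\in\mathcal Z}$ as a vector of $\R^D$, with $D=d(d+1)$. Let $\beta_s$ be the isotropic Cauchy process in $\R^D$, i.e.\ the L\'evy process with $\E e^{i\beta_s\cdot u}=e^{-s|u|}$. For $0<\nu\le1$, set $\Theta_s:=s\ep+\nu\beta_s\cdot e$. Given a deterministic unit vector $\Psi_\hbar^{in}$, we define
\begin{equation}\label{dyn}
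\Psi_\hbar(t):=e^{-iN[\Theta_s]}\Phi(s)\Big|_{s=t/\hbar},\qquad
i\partial_s\Phi=\lambda\,(\alpha_{\Theta_s}H_I)\,\Phi,\quad\Phi(0)=\Psi_\hbar^{in}.
\end{equation}
This is the interaction picture for the Schr\"odinger equation
\[
i\hbar\partial_t\Psi_\hbar=\big(N[\ep+\nu\dot\beta(t)\cdot e]+\sqrt\hbar\,H_I\big)\Psi_\hbar,
\]
where $\beta(t)=\hbar\beta_{t/\hbar}$ is again a standard Cauchy process. The particle number is conserved.

Write $\la A\ra_t:=\E\la\Psi_\hbar(t),A\Psi_\hbar(t)\ra$. Let $\cL_0$ be the generator of the semigroup $P_s:=\E\alpha_{\Theta_s}$. Since $\beta$ has stationary independent increments,
\begin{equation}\label{gen}
\lambda^2\frac d{dt}\la A\ra_t=\la\cL_0A+\lambda\cL_IA\ra_t,\qquad
\cL_0A=i[N[\ep],A]+c_D\nu\ \mathrm{p.v.}\!\int_{\R^D}\frac{\alpha_{b\cdot e}A-A}{|b|^{D+1}}\,db.
\end{equation}
With the notation $\Delta g:=g(p_1)+g(p_2)-g(p_3)-g(p_4)$, the operator $\cL_0$ multiplies $\hat a^*_{p_1}\hat a^*_{p_2}\hat a_{p_4}\hat a_{p_3}$ by $i\Delta\ep-\nu|\Delta e|$. We shall use the coordinates
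\begin{equation}\label{coord}
p_1=p,\qquad p_3=p+\xi,\qquad p_4=p+\eta,\qquad p_2=p+\xi+\eta+\zeta,
\end{equation}
so that momentum conservation reads $\zeta=0$. For $\varphi_y(p):=e^{ip\cdot y}$,
\begin{equation}\label{Dphi}
\Delta\varphi_y\big|_{\zeta=0}=e^{ip\cdot y}(1-e^{i\xi\cdot y})(1-e^{i\eta\cdot y}).
\end{equation}

\begin{lemma}\label{L-coer}
If $\zeta=0$, then $c|\xi||\eta|\le|\Delta e|\le C|\xi||\eta|$.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{Dphi}. The functions $h(z)=|1-e^{i\xi\cdot z}|$ and $h'(z)=|1-e^{i\eta\cdot z}|$ are even and subadditive. Choose $i,j$ with $h(\mathbf e_i)\ge c|\xi|$ and $h'(\mathbf e_j)\ge c|\eta|$. If $h'(\mathbf e_i)\ge\frac12h'(\mathbf e_j)$, use the component $z=\mathbf e_i$ of $\Delta e$. If $h(\mathbf e_j)\ge\frac12h(\mathbf e_i)$, use $z=\mathbf e_j$. Otherwise $i\ne j$, and $z=\mathbf e_i+\mathbf e_j$ satisfies $h(z)h'(z)\ge\frac14h(\mathbf e_i)h'(\mathbf e_j)$.
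\end{proof}

A \emph{polynomial} is a series $A=\sum c_\mu\mu$ of monomials $\mu$ of bounded degree in the symbols $a_x,a^*_x$, with $x\in\Z^d$. It acts on Fock space by reduction of the sites modulo $L$. It is \emph{neutral} if each monomial has as many creation as annihilation operators. The range of $\mu$ is $R(\mu):=1+\max|x|$, the maximum being taken over its sites, and
\[
|A|_k:=\sum|c_\mu|R(\mu)^k,\qquad k=0,1.
\]
Clearly $\|A\|\le|A|_0$, and $|\cL_IA|_k\le C|A|_k$ by the Leibniz rule. Translations $\tau_xa_y=a_{x+y}$ commute with $\alpha_\Theta$ and $\cL_I$. For $\chi\in\ell^1$ and integers $1\le\ell\le L$, set
\[
\chi*A:=\sum_x\chi(x)\tau_xA,\qquad\Av_\ell A:=\ell^{-d}\sum_{x\in\{0,\ldots,\ell-1\}^d}\tau_xA.
\]
If $\hat\chi$ is supported in $|\zeta|\le\kappa$, Bernstein's inequality gives
\begin{equation}\label{Bern}
\|\chi(\cdot+x)-\chi\|_{\ell^1}\le C\kappa|x|\|\chi\|_{\ell^1},\qquad
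\|\chi*(A-\Av_\ell A)\|\le C\kappa\ell\|\chi\|_{\ell^1}\|A\|.
\end{equation}

\begin{lemma}\label{L-poly}
Let $A,A'$ be polynomials.

\noindent(1) If $A$ is even, then $\|[\Av_\ell A,A']\|\le C\ell^{-d}|A|_0|A'|_0$ and $\|\tau_x\Av_\ell A-\Av_\ell A\|\le C|x|\|A\|/\ell$.

\noindent(2) If $A$ is odd, then $\|g*A\|\le C\|g\|_{\ell^2(\Lambda)}|A|_0$.

\noindent(3) One has $\|\cL_I\alpha_\Theta A\|\le C|A|_0$, uniformly in $\Theta$.
\end{lemma}

\begin{proof}
Only a bounded number of translates of a monomial share a site with another given monomial. This proves the first inequality in (1), and the second one is obvious. If $\mu$ is an odd monomial, the same fact gives
\[
\|g*\mu\|^2\le\|\{(g*\mu)^*,g*\mu\}\|\le C\|g\|_{\ell^2}^2,
\]
which proves (2). Finally, $\alpha_\Theta a_x=g*a_0$ with $\|g\|_{\ell^2}=1$, so that $\cL_I\alpha_\Theta a_x=g*\cL_Ia_0$ is bounded by (2). The Leibniz rule gives (3).
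\end{proof}

The many-body version of the Wigner transform takes its values in operators. For a smooth function $\phi(X,p)=\sum_y\phi_y(X)e^{ip\cdot y}$ on $\T^d\times\BZ$, set
\[
W_\hbar[\phi]:=L^{-d}\sum_{x\in\Lambda,\,y\in\Z^d}\phi_y(\hbar x)\,\tau_xO_y,\qquad O_y:=a_0^*a_y.
\]

\begin{definition}
A family of unit vectors $\Psi_\hbar$ has \emph{profile} $f\in L^\infty(\T^d\times\BZ)$ if, for each smooth $\phi$,
\[
\Big\|\Big(W_\hbar[\phi]-\iint\phi f\,dXdp\Big)\Psi_\hbar\Big\|\to0\quad\text{ as }\hbar\to0.
\]
\end{definition}

We also need local occupation numbers. For $q\in\frac{2\pi}\ell\Z^d$, let $c_q:=\ell^{-d/2}\sum e^{-iq\cdot x}a_x$, the sum being taken over the box $\{0,\ldots,\ell-1\}^d$. Set $F_\ell(p):=c_q^*c_q$, where $q$ is the grid point nearest to $p$. The operators $F_\ell(p)$ are commuting projections, and
\begin{equation}\label{box}
\Big\|\Av_\ell O_y-\int_\BZ e^{ip\cdot y}F_\ell(p)dp\Big\|\le C|y|/\ell.
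\end{equation}
Indeed, $\sum_qe^{iq\cdot y}c_q^*c_q$ is the sum of the $a_x^*a_{x+y}$ over the box, with $x+y$ reduced modulo $\ell$. On each joint eigenspace of these projections, $F_\ell$ is an element of
\[
\mathcal B:=\{g\in L^\infty(\BZ)\,:\,0\le g\le1\}.
\]
Thus every bounded function $h$ on $\mathcal B$ defines an operator $h(F_\ell)$, of norm at most $\sup|h|$. This applies to the value $\la A\ra_g$ of a neutral polynomial in the quasifree state on $\Z^d$ with momentum distribution $g$. This value is given by Wick's rule
\[
\la a^*_{x_1}\cdots a^*_{x_n}a_{y_n}\cdots a_{y_1}\ra_g=\det\Big(\int_\BZ e^{ip\cdot(y_j-x_i)}g(p)dp\Big)_{1\le i,j\le n}.
\]

All our estimates are expressed in terms of the averaged state
\[
\omega(A):=\frac1T\int_0^T\la\Av_LA\ra_t\,dt,\qquad\|A\|_\omega:=\omega(A^*A)^{1/2}.
\]
Notice that $\|A'A\|_\omega\le\|A'\|\|A\|_\omega$. Each operator is the sum of its Fourier components $A^\zeta:=L^{-d}\sum_xe^{i\zeta\cdot x}\tau_xA$, with $\zeta\in\Lambda^*$. For $\omega$, as for any translation invariant state, these components are orthogonal, so that
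\begin{equation}\label{Planch}
\|\chi*A\|_\omega^2=\sum_{\zeta\in\Lambda^*}|\hat\chi(\zeta)|^2\|A^\zeta\|_\omega^2.
\end{equation}
Integrating \eqref{gen} in time shows that $\omega$ is almost stationary:
\begin{equation}\label{stat}
|\omega(\cL_0A+\lambda\cL_IA)|\le C\lambda^2\|A\|.
\end{equation}
Applying this to $P_sA$, using Lemma \ref{L-poly} (3) and integrating in $s$, we obtain
\begin{equation}\label{stat2}
|\omega(P_sA)-\omega(A)|\le C\lambda s|A|_0.
\end{equation}

\section{The collision integral}\label{S-coll}

In this section $\zeta=0$, integrals in the momenta are taken with respect to $dp\,d\xi\,d\eta$ unless another measure is indicated, and $V:=\hat w(\xi)-\hat w(\eta)$. We denote by $\|\Phi\|_{\mathcal A}$ the sum of the moduli of the Fourier coefficients of $\Phi$.

For $g\in L^\infty(\BZ)$, let $u_g(s,\cdot)$ be the sequence of Fourier coefficients of $e^{is\ep}g$. We use the dispersive estimate (compare \cite{HL,LS})
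\begin{equation}\label{disp}
\|u_1(s)\|_{\ell^4}^4\le\|u_1(s)\|_{\ell^3}^3\le C\la s\ra^{-4/3}.
\end{equation}
To check it for $|s|\ge1$, observe that $u_1$ is a product of $d$ one-dimensional oscillatory integrals. In each of them, the region $|\cos p|\le|s|^{-1/9}$ contributes a sequence with squared $\ell^2$ norm $O(|s|^{-1/9})$ and, by van der Corput's lemma, $\ell^\infty$ norm $O(|s|^{-1/3})$. The complement contributes a sequence with $\ell^2$ norm at most $1$ and $\ell^\infty$ norm $O(|s|^{-4/9})$. Hence $\|u_1(s)\|^3_{\ell^3}\le C|s|^{-4d/9}$.

Expanding the constraint $p_1+p_2=p_3+p_4$ in Fourier series gives
\begin{equation}\label{quad}
\Big|\int e^{is\Delta\ep}g^{(1)}(p_1)g^{(2)}(p_2)\overline{g^{(3)}(p_3)g^{(4)}(p_4)}\Big|\le\prod_{i=1}^4\|u_{g^{(i)}}(s)\|_{\ell^4}.
\end{equation}
The integral equals $\|u_g(s)\|_{\ell^4}^4$ if all four functions are equal to $g$. It is bounded by $\|g\|_{L^1}\|u_1(s)\|^3_{\ell^3}$ if one of them is $g$ and the others are $1$. By \eqref{disp}, the positive measures with density $\int_\R e^{is\Delta\ep-\sigma|s|}ds$ therefore have uniformly bounded marginal densities in each $p_i$, and their Fourier coefficients converge as $\sigma\to0^+$. Their weak limit $\Sigma$ is the definition of $2\pi\delta(\Delta\ep)$, and $\cC$ is defined on $\mathcal B$ by
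\[
\int_\BZ\varphi\,\cC[g]dp=\tfrac12\int V^2\varphi(p_1)\cG[g]\,d\Sigma=\tfrac18\int V^2\Delta\varphi\,\cG[g]\,d\Sigma.
\]
Thus $\cC[g]=(1-g)\cC^+[g]-g\,\cC^-[g]$. Since $\Sigma$ has bounded marginals,
\begin{equation}\label{Lip}
0\le\cC^\pm[g]\le C,\qquad\|\cC^\pm[g]-\cC^\pm[g']\|_{L^2}+\|\cC[g]-\cC[g']\|_{L^2}\le C\|g-g'\|_{L^2}.
\end{equation}
As in \cite{Do}, it follows that for each measurable $0\le f^{in}\le1$, equation \eqref{UU} has a unique solution $f\in C([0,\infty);L^2(\T^d\times\BZ))$ with $0\le f\le1$. Indeed, the linear equation obtained by freezing $\cC^\pm$ preserves these bounds, and defines a contraction on a time interval independent of the data.

Choose a smooth dyadic partition of unity $(\psi_\delta)_{\delta=1,\frac12,\frac14,\ldots}$ on $\BZ\setminus\{0\}$, with $\psi_\delta$ even and supported where $|\xi|$ is comparable to $\delta$. We call $\psi_\delta(\xi)\psi_{\delta'}(\eta)\Phi$ the \emph{block} $(\delta,\delta')$ of a function $\Phi$. Its \emph{scaled derivatives} are its derivatives of order $\le4d+2$ with respect to $\partial_p,\delta\partial_\xi,\delta'\partial_\eta$. If they are bounded by $K$, integration by parts shows that its Fourier coefficients $c(u,x,u')$ in $(p,\xi,\eta)$ satisfy
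\begin{equation}\label{block}
\sum(1+|u|+\delta|x|+\delta'|u'|)\,|c(u,x,u')|\le CK.
\end{equation}
The same is true of functions depending also on $\zeta$ and supported in $|\zeta|\le2\kappa$, if we include $\kappa\partial_\zeta$ among the scaled derivatives. Set $m:=4d+4$. By \eqref{Dphi} and Lemma \ref{L-coer}, on the block $(\delta,\delta')$ the functions
\begin{equation}\label{scaled}
\frac{V}{\max(\delta,\delta')},\qquad\frac{\Delta\varphi_y}{\la y\ra^m\delta\delta'},\qquad\frac{\Delta\ep}{\delta\delta'},\qquad\frac{|\Delta e|}{\delta\delta'}
\end{equation}
have bounded scaled derivatives, and the last one is bounded below.

\begin{lemma}\label{L-coll}
For $g\in\mathcal B$ and $0<\kappa_0\le1$, set
\[
c_y(g):=\int_\BZ\varphi_y\,\cC[g]dp,\qquad
\tilde c_y(g):=\frac14\sum_{\delta,\delta'\ge\kappa_0}\int\psi_\delta(\xi)\psi_{\delta'}(\eta)\frac{V^2\Delta\varphi_y\,\cG[g]}{\nu|\Delta e|-i\Delta\ep}.
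\]
Then $c_y$ is weakly-$*$ continuous on $\mathcal B$. Moreover $|\tilde c_y|\le C\la y\ra^m$, and $\la y\ra^{-m}|\tilde c_y-c_y|\to0$ uniformly in $y$ and $g$ as $\nu,\kappa_0\to0$.
\end{lemma}

\begin{proof}
The quartic terms in $\cG[g]$ cancel, so that each of the remaining terms is independent of one of the $p_i$. Besides $\int_\R\|u_g(s)\|^4_{\ell^4}ds\le C$, because the measures approximating $\Sigma$ have bounded mass. Multiplying $g$ by $\varphi_y$ merely translates $u_g$. Hence \eqref{disp}, \eqref{quad} and H\"older's inequality imply that, for any family of functions $\Phi_s$,
\begin{equation}\label{tail}
\int_{|s|\ge S}\Big|\int e^{is\Delta\ep}\Phi_s\,\cG[g]\Big|ds\le C\la S\ra^{-1/12}\sup_s\|\Phi_s\|_{\mathcal A},\qquad S\ge0.
\end{equation}
Now $c_y(g)=\frac18\int_\R ds\int e^{is\Delta\ep}V^2\Delta\varphi_y\,\cG[g]$. This holds for smooth $g$ by definition, and on $\mathcal B$ by \eqref{Lip}, \eqref{tail} and density. Any three of the $p_i$ are independent coordinates, so that the integral over $|s|\le S$ is weakly-$*$ continuous in $g$. By \eqref{tail}, so is $c_y$.

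Exchanging $(p_1,p_2)$ and $(p_3,p_4)$, we see that $\tilde c_y$ is given by the same formula, with $V^2\Delta\varphi_y$ replaced by
\[
\Phi_s=\sum_{\delta,\delta'\ge\kappa_0}\psi_\delta(\xi)\psi_{\delta'}(\eta)\,e^{-\nu|s||\Delta e|}\,V^2\Delta\varphi_y.
\]
The exponential has bounded scaled derivatives, uniformly in $\nu s$. By \eqref{block} and \eqref{scaled}, $\|\Phi_s\|_{\mathcal A}\le C\la y\ra^m\sum\delta\delta'\le C\la y\ra^m$. On the other hand $\Phi_s\to V^2\Delta\varphi_y$ in $L^1$, uniformly in $y$ and in $|s|\le S$. We conclude with \eqref{tail}.
\end{proof}

\section{Velocity averaging for arbitrary $N$-fermion states}\label{S-VA}

Let $j(p,\zeta)=\sum_ye^{ip\cdot y}\hat\chi_y(\zeta)$, where $\chi_y\in\ell^1(\Z^d)$. We associate to this symbol the observable and the norm
\[
n_j:=\sum_y\chi_y*O_y=L^{-d}\sum_{p,\zeta\in\Lambda^*}j(p,\zeta)\,\hat a^*_{p+\zeta}\hat a_p,\qquad[j]:=\sum_y\la y\ra^m\|\chi_y\|_{\ell^1}.
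\]
Let $\mathcal S_\kappa$ be the set of symbols supported in $|\zeta|\le\kappa$ with $[j]\le1$. The next estimate bounds the oscillations in $x$ of the velocity averages $\tau_xO_y$ in terms of the source
\[
\varrho(\kappa):=\sup_{j\in\mathcal S_{2\kappa}}|\omega(\cL_0(n_j^*n_j))|.
\]

\begin{proposition}\label{P-VA}
For $\hbar\le\kappa\le1$ and $y\in\Z^d$,
\[
\sum_{\kappa/2\le|\zeta|\le\kappa}\|O_y^\zeta\|_\omega^2\le C\la y\ra^C\big(\kappa+\varrho(\kappa)/\kappa\big)^c.
\]
\end{proposition}

\begin{proof}
Let $j=e^{ip\cdot y}\psi(\zeta/\kappa)$, where $0\le\psi\le1$ is smooth, supported in $\frac14\le|\zeta|\le2$ and equal to $1$ for $\frac12\le|\zeta|\le1$. By \eqref{Planch}, it is enough to bound $h(0,0)$, where
\[
h(s,b):=\|\alpha_{s\ep+b\cdot e}\,n_j\|_\omega^2\le C.
\]
One has $\alpha_\Theta n_j=n_{j^\Theta}$, with $j^\Theta=e^{i\Theta(p+\zeta)-i\Theta(p)}j$. Let $Z\ge1$ and $S:=Z/\kappa$. In the region $0\le s\le S$, $|b|\le Z^2/\kappa$, the derivatives of this phase with respect to $\partial_p$ and $\kappa\partial_\zeta$ are $O(Z^2)$. In this region, therefore,
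\[
[j^{s\ep+b\cdot e}]^2\le K:=C(\la y\ra Z)^C.
\]
The process $\nu\beta_s$ leaves the ball of radius $Z^2/\kappa$ before time $S$ with probability at most $C/Z$. Let $\Omega$ be the complementary event. The generator of the process $(s,\nu\beta_s)$, applied to $h$, gives $\omega(\cL_0\alpha_{s\ep+b\cdot e}(n_j^*n_j))$. Dynkin's formula, stopped at the exit time of the ball, yields
\begin{equation}\label{Dynkin}
h(0,0)\le\frac1S\int_0^S\E\big(\mathbf 1_\Omega h(s,\nu\beta_s)\big)ds+\frac CZ+KS\varrho(\kappa).
\end{equation}

We now use the Pauli principle. Let $r:=\lceil\kappa^{-1/2}\rceil$. By \eqref{Bern} and \eqref{box}, on $\Omega$ the operator $n_{j^{\Theta_s}}$ is within distance $C\sqrt{K\kappa}$ of
\[
\tilde n_s:=\sum_{\zeta\in\Lambda^*}\int_\BZ j^{\Theta_s}(p,\zeta)F_r(p)^\zeta\,dp,\qquad\text{ where }\quad\sum_\zeta\|F_r(p)^\zeta\|_\omega^2=\omega(F_r(p))\le1.
\]
Set $E_\zeta(p):=\ep(p+\zeta)-\ep(p)=2\sum_i\sin(\zeta_i/2)\sin(p_i+\zeta_i/2)$. We expand the square, take the expectation, and use the inequality $|\int_0^Se^{-zs}ds|\le2/|z|$ for $\re z\ge0$, to find
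\[
\frac1S\int_0^S\E\|\tilde n_s\|_\omega^2ds\le\sum_{\kappa/4\le|\zeta|\le2\kappa}\iint\frac{C\,\|F_r(p)^\zeta\|_\omega\|F_r(p')^\zeta\|_\omega}{1+S|E_\zeta(p)-E_\zeta(p')|}\,dp\,dp'.
\]
For such $\zeta$, the set where $E_\zeta$ lies in a given interval of length $\sigma\kappa$ has measure at most $C\sqrt\sigma$. By Schur's test, the right-hand side is at most $CZ^{-1/2}$. Inserting this in \eqref{Dynkin} gives
\[
h(0,0)\le CZ^{-1/2}+C(\la y\ra Z)^C\big(\kappa+\varrho(\kappa)/\kappa\big).
\]
If $\kappa+\varrho(\kappa)/\kappa\le1$, we choose for $Z$ a small negative power of this number. Otherwise there is nothing to prove.
\end{proof}

By \eqref{stat} one has $\varrho(\kappa)\le C\lambda$, and this is enough at high frequencies. Summing over dyadic shells gives the following statement.

\begin{corollary}\label{C-VA}
For $\sqrt\lambda\le\kappa\le1$, one has $\sum_{\sqrt\lambda\le|\zeta|\le\kappa}\|O_y^\zeta\|_\omega^2\le C\la y\ra^C\kappa^c$.
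\end{corollary}

\begin{remark}
The noise plays no useful role in this section: Corollary \ref{C-VA} holds for $\nu=0$, with the same proof. The obstruction found in \cite{GM} for one-particle pure states is concentration in the momentum variable. For $N$-fermion pure states, it is excluded by the inequality $F_r(p)\le1$.
\end{remark}

\section{Using velocity averaging to prove Wick's rule}\label{S-Wick}

The relaxation of free Fermi gases to quasifree states is a classical subject \cite{LR,HKK}. Here we need a quantitative statement for the interacting gas, with no clustering assumption. We obtain it by bounding an odd operator by its anticommutator with its adjoint, a device used for other purposes in \cite{Ch,HO}.

\begin{theorem}\label{T-Wick}
For each $n\ge1$, there exists $c_n>0$ such that, for every neutral polynomial $A$ of degree at most $2n$, all $0<\nu\le1$ and all integers $1\le\ell\le\lambda^{-1/4}$,
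\[
\big\|\Av_\ell A-\la A\ra_{F_\ell}\big\|_\omega\le C\nu^{-1}\ell^{-c_n}|A|_1.
\]
\end{theorem}

\begin{proof}
We may assume that $A$ is a monomial of range $R\le\ell$. Call \emph{negligible} any quantity bounded by $C(R/\nu)^C\ell^{-c}$. Since the left-hand side is at most $2$, it suffices to prove that it is negligible, and then to raise the bound to a small power. We argue by induction on $n$, the case $n=1$ being \eqref{box}. After normal ordering and a translation, $A=a_0^*\mu$, where $\mu=b_1\cdots b_{2n-1}$ and each $b_i$ is a creation or annihilation operator at some site.

\smallskip
\noindent\emph{Step 1: reduction to an odd operator.} Let $\mu_i$ be $(-1)^{i-1}$ times the monomial $\mu$ with $b_i$ removed. Let $I$ be the set of $i$ for which $b_i$ is an annihilation operator. Wick's rule is the recursion $\la A\ra_g=\sum_{i\in I}\la a_0^*b_i\ra_g\la\mu_i\ra_g$. By the induction hypothesis and \eqref{box}, it remains to prove that $\|Y\|_\omega$ is negligible, where
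\[
Y:=\Av_\ell A-\sum_{i\in I}\Av_\ell(a_0^*b_i)\,\Av_\ell\mu_i.
\]
By translation invariance, $\omega(Y^*Y)$ is the average over $z\in\{0,\ldots,\ell-1\}^d$ of $\omega(Y'a_0^*\vartheta)$, where
\[
Y':=\tau_{-z}Y^*,\qquad\vartheta:=\mu-\sum_{i\in I}b_iM_i,\qquad M_i:=\tau_{-z}\Av_\ell\mu_i.
\]
Fix $z$ and set $\theta:=Y'\vartheta$. This is an odd polynomial with $|\theta|_0\le C$. By Lemma \ref{L-poly} (1), we must show that $\omega(a_0^*\theta)$ is negligible.

Let $S:=\ell^\sigma$, where $\sigma>0$ will be chosen small, and $\ell':=\lceil S^{1/4}\rceil$. Set $A_i:=\mu_i-M_i$ for $i\in I$, and $A_i:=\mu_i$ otherwise. We claim that
\begin{equation}\label{twoblock}
\|\Av_{\ell'}A_i\|_\omega\text{ is negligible for }i\in I.
\end{equation}
Indeed $\Av_{\ell'}A_i=\Av_{\ell'}\mu_i-\tau_{-z}\Av_\ell\mu_i+O(\ell'/\ell)$. We apply the induction hypothesis and \eqref{box} at both scales, and we compare the two resulting determinants factor by factor, reordering the factors by Lemma \ref{L-poly} (1). This reduces \eqref{twoblock} to the same statement for $\Av_{\ell'}O_y-\tau_{-z}\Av_\ell O_y$, with $|y|\le2R$. The corresponding multiplier in \eqref{Planch} is bounded by $C\min(1,\ell|\zeta|,1/(\ell'|\zeta|))$. It is negligible unless $\ell^{-2}\le|\zeta|\le(\ell')^{-1/2}$, and this range is handled by Corollary \ref{C-VA}, since $\ell^{-2}\ge\sqrt\lambda$.

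\smallskip
\noindent\emph{Step 2: time averaging.} Write $\alpha_s:=\alpha_{\Theta_s}$. Then $\alpha_sa_0=G_s*a_0$, where
\[
G_s(x):=L^{-d}\sum_{p\in\Lambda^*}e^{-i\Theta_s(p)-ip\cdot x},\qquad\|G_s\|_{\ell^2(\Lambda)}=1.
\]
The map $U_sB:=\sum_x\overline{G_s(x)}\tau_{-x}B=\sum_\zeta e^{i\Theta_s(-\zeta)}B^\zeta$ commutes with the $\alpha_\Theta$, and satisfies $U_s\alpha_sa_0=a_0$. For every translation invariant state $\omega'$, it preserves the forms $\omega'(B^*B')$ and $\omega'(B'B^*)$. Set $\theta_s:=U_s\alpha_s\theta$. Then $\|\theta_s\|\le C$ by Lemma \ref{L-poly} (2), and \eqref{stat2} gives
\[
\omega(a_0^*\theta)=\E\,\omega(a_0^*\theta_s)+O(\lambda s).
\]
We average over $0\le s\le S$ and use the inequality $|\omega(a_0^*B)|^2\le\omega(\{B^*,B\})$. Since the increments of $\Theta_s$ are stationary and independent,
\begin{equation}\label{anti}
|\omega(a_0^*\theta)|^2\le C\lambda S+\frac C{S^2}\int_0^S\!\!\int_0^S\big|\E\,(\omega\circ P_{s'})(\{\theta^*,\theta_s\})\big|\,ds\,ds'.
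\end{equation}
It is therefore enough to bound $\E\,\omega'(\{\theta^*,\theta_s\})$, where $\omega':=\omega\circ P_{s'}$ with $s'\le S$, and where $\sqrt S\le s\le S$. Notice that $\omega'$ is a deterministic, translation invariant state.

\smallskip
\noindent\emph{Step 3: expansion of the anticommutator.} Outside an event of probability $O(1/S)$, one has $|\beta_s|\le S^2$, and hence $\sum_x\la x\ra|G_s(x)|\le CS^C$. The operators $Y'$, $M_i$ and their images under $\alpha_s$ are then sums of products of averages over boxes of side $\ell$ of even polynomials, whose $|\cdot|_0$ norms are at most $CS^C$. By Lemma \ref{L-poly} (1), we may treat them as translation invariant and as commuting with all other factors, at the cost of an error $CS^C/\ell$. We choose $\sigma$ so that this error is negligible.

Let $\mu'=b_1'\cdots b'_{2n'-1}$ be another odd product of linear combinations of creation and annihilation operators, each of norm at most $1$. Moving the $b'_k$ through $\mu$ one at a time gives
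\[
\{\mu^*,\mu'\}=\sum_{i,k}\{b_i^*,b'_k\}\,\mu_i^*\mu'_k+O\Big(\max_{i,k}|\{b_i^*,b'_k\}|^2\Big).
\]
For $b'_k=\tau_{-x}\alpha_sb_k$, the number $\{b_i^*,b'_k\}$ equals $G_s(x+y_{ik})$ if $i,k\in I$, equals $\overline{G_s(x+y_{ik})}$ if $i,k\notin I$, and vanishes otherwise. Here $y_{ik}$ is the difference of the two sites. We apply this to each pair of terms in $\vartheta$, multiply by $\overline{G_s(x)}$ and sum over $x$. Up to an error $C\|G_s\|^3_{\ell^3}+CS^C/\ell$, we find
\[
\{\theta^*,\theta_s\}\simeq\sum_{i,k}\sum_xg_{ik}(x)\,A_i^*\,\tau_{-x}\big(\alpha_s(A_k)\,Y'^*\alpha_s(Y')\big),\qquad g_{ik}(x):=\overline{G_s(x)}\{b_i^*,\tau_{-x}\alpha_sb_k\}.
\]
Under $\omega'$, the translation can be moved to the first factor. By the Cauchy--Schwarz inequality and \eqref{Planch}, up to negligible terms,
\begin{equation}\label{contr}
\big|\E\,\omega'(\{\theta^*,\theta_s\})\big|\le C\,\E\|G_s\|^3_{\ell^3}+C\sum_{i,k}\Big(\sum_\zeta\E|\hat g_{ik}(-\zeta)|^2\,\|A_i^\zeta\|^2_{\omega'}\Big)^{1/2}.
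\end{equation}

If $i,k\in I$, then $\hat g_{ik}(\zeta)$ is the mean over $p\in\Lambda^*$ of $e^{i\Theta_s(p+\zeta)-i\Theta_s(p)}$ times a deterministic phase. By Lemma \ref{L-coer},
\[
\E|\hat g_{ik}(\zeta)|^2\le L^{-d}\sum_{\eta\in\Lambda^*}e^{-c\nu s|\zeta||\eta|}\le\min\Big(1,\frac C{\nu s|\zeta|}\Big).
\]
Splitting at $|\zeta|=1/\ell'$, we bound the sum over $\zeta$ in \eqref{contr} by $C\|\Av_{\ell'}A_i\|^2_{\omega'}+C\ell'/(\nu s)$. This is negligible by \eqref{twoblock} and \eqref{stat2}.

If $i,k\notin I$, the random phase is $e^{i\Theta_s(p)+i\Theta_s(\zeta-p)}$ instead, and Lemma \ref{L-coer} gives
\[
\E|\hat g_{ik}(\zeta)|^2\le L^{-2d}\sum_{p,p'\in\Lambda^*}e^{-c\nu s|p-p'||p+p'-\zeta|}\le C(\nu s)^{-1/2},
\]
uniformly in $\zeta$. The same estimate applied to $\overline{G_s}^2$ and averaged over $\zeta$ gives $\E\|G_s\|_{\ell^4}^4\le C(\nu s)^{-1/2}$. Since $\|G_s\|^3_{\ell^3}\le\|G_s\|^2_{\ell^4}$, all the terms in \eqref{contr} are negligible. By \eqref{anti}, this concludes the proof.
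\end{proof}

\section{Fermi's golden rule and semiclassical velocity averaging}\label{S-FGR}

In \eqref{gen}, the interaction changes $\la n_j\ra_t$ at a rate of order $1/\lambda$. We remove this term by a corrector, as in the perturbed test function method \cite{PSV}. The difficulty comes from forward scattering, i.e.\ from small values of $|\xi||\eta|$, where the noise has almost no effect. From now on
\[
\ell:=\lfloor\lambda^{-1/4}\rfloor,\qquad\kappa_0:=\ell^{-c_*/2},\qquad c_*:=\min(c_3,1),
\]
the number $\hbar$ is small, and $M$ denotes any quantity of the form $C(\nu^{-1}\log L)^C$.

\begin{proposition}\label{P-FGR}
Let $\hbar\le\kappa\le2\sqrt\lambda$. There exist polynomials $B_y$ of degree $4$, with $|B_y|_0\le M\la y\ra^m$, having the following properties. For $j\in\mathcal S_\kappa$, set $Q:=\cL_In_j$ and $B:=\sum_y\chi_y*B_y$. Then
\begin{equation}\label{FGR1}
\|Q\|_\omega+\Big\|\cL_IB-\sum_y\chi_y*\tilde c_y(F_\ell)\Big\|_\omega\le M\lambda^c.
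\end{equation}
Moreover, if $n=n_j-z$ with $z\in\mathbb C$ and $|z|\le1$,
\begin{equation}\label{FGR2}
\|n^*Q+\cL_0(n^*B)\|\le M\kappa.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the corrector.} For a function $\Phi$ of four momenta, set
\[
\Op(\Phi):=L^{-2d}\sum\Phi(p_1,p_2,p_3,p_4)\,\hat a^*_{p_1}\hat a^*_{p_2}\hat a_{p_4}\hat a_{p_3}.
\]
Expanding $\Phi$ in Fourier series, we regard $\Op(\Phi)$ as a polynomial, with $|\Op(\Phi)|_0=\|\Phi\|_{\mathcal A}$. One has $\chi*\Op(\Phi)=\Op(\hat\chi(\zeta)\Phi)$. Now $\cL_IO_y$ is a normally ordered quartic polynomial with $|\cL_IO_y|_1\le C\la y\ra$, and the sum of its translates is $i[H_I,N[\varphi_y]]$. Hence the restriction to $\zeta=0$ of its antisymmetrized symbol is
\[
q_y(p,\xi,\eta):=-\tfrac i4V\Delta\varphi_y\big|_{\zeta=0}.
\]
We extend $q_y$ as a function independent of $\zeta$ in the coordinates \eqref{coord}. Setting $\zeta=0$ in a symbol amounts to translating each monomial by at most its range. Thus \eqref{Bern} shows that $Q=\sum_y\chi_y*\Op(q_y)+O(\kappa)$ in operator norm.

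Let $\mathcal D:=\nu|\Delta e|-i\Delta\ep$, let $\mathcal D_0$ be its value at $\zeta=0$, and define
\[
B_y:=\sum_{\delta\delta'\ge C_0\kappa}\Op(b_y^{\delta,\delta'}),\qquad b_y^{\delta,\delta'}:=\psi_\delta(\xi)\psi_{\delta'}(\eta)\,q_y/\mathcal D_0,
\]
with $C_0$ large. There are $O(\log^2L)$ terms in this sum. By \eqref{scaled},
\begin{equation}\label{bblock}
\text{the scaled derivatives of }b_y^{\delta,\delta'}\text{ are bounded by }M\la y\ra^m\max(\delta,\delta'),
\end{equation}
so that $|B_y|_0\le M\la y\ra^m$ by \eqref{block}. The blocks of $q_y$ that have been left out have total $\mathcal A$ norm at most $C\la y\ra^m\sum_{\delta\delta'<C_0\kappa}\delta\delta'\le M\la y\ra^m\kappa$.

Consider a remaining block, and $|\zeta|\le2\kappa$. The vector $\Delta e/(\delta\delta')$ differs from its value at $\zeta=0$ by $\kappa/(\delta\delta')$ times a function with bounded scaled derivatives. If $C_0$ is large, it stays away from $0$. Hence $(\mathcal D-\mathcal D_0)/\kappa$ has bounded scaled derivatives. Since $\cL_0\Op(\Phi)=-\Op(\mathcal D\Phi)$, we conclude that
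\begin{equation}\label{homol}
\|Q+\cL_0B\|\le M\kappa.
\end{equation}
Commuting $n_j$ with a hopping term produces discrete derivatives of the $\chi_y$. By \eqref{Bern},
\begin{equation}\label{slow}
\|\alpha_{b\cdot e}n-n\|\le C\min(1,\kappa|b|),\qquad\|\alpha_{b\cdot e}n+\alpha_{-b\cdot e}n-2n\|\le C\min(1,\kappa|b|)^2,
\end{equation}
and $\|\cL_0n\|\le C\kappa$. Likewise $\|\alpha_{b\cdot e}B-B\|\le M\min(1,|b|)$. Then \eqref{FGR2} follows from \eqref{homol} and from the identity
\begin{equation}\label{carre}
\cL_0(n^*B)=(\cL_0n^*)B+n^*\cL_0B+c_D\nu\int(\alpha_{b\cdot e}n-n)^*(\alpha_{b\cdot e}B-B)\frac{db}{|b|^{D+1}}.
\end{equation}

\smallskip
\noindent\emph{Step 2: collisions.} By Wick's rule, $\la\Op(\Phi)\ra_g$ involves only the values of $\Phi$ at points where $\zeta=0$ and either $\xi=0$ or $\eta=0$. Since $q_y$ vanishes there, $\la\cL_IO_y\ra_g=0$ for all $g$. Theorem \ref{T-Wick} gives
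\begin{equation}\label{Qsmall}
\|\Av_r\cL_I(a_x^*a_y)\|_\omega\le Mr^{-c_*}(1+|x|+|y|),\qquad1\le r\le\ell.
\end{equation}
Since $\kappa\ell\le2/\ell$, this and \eqref{Bern} prove the bound on $\|Q\|_\omega$.

Let $B_y^{loc}$ be the sum of the terms in $B_y$ with $\delta,\delta'\ge\kappa_0$. All such blocks are present, because $\kappa_0^2\ge C_0\kappa$. By \eqref{block} and \eqref{bblock}, $|\cL_IB_y^{loc}|_1\le M\la y\ra^m/\kappa_0$.

The quasifree value of this polynomial is given by the usual computation (see \cite{ESY,LS}). Let $J=\hat a^*_{p_1}\hat a^*_{p_2}\hat a_{p_4}\hat a_{p_3}$ with $\zeta=0$, and consider a state in which the occupation numbers are independent with means $g(p)$. The only term of $H_I$ which contributes to the mean of $[H_I,J]$ is $L^{-d}VJ^*$, and the mean of $[J^*,J]$ is $\cG[g]$. Letting the volume tend to infinity for smooth $g$, and then using density, we get
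\[
\la\cL_I\Op(\Phi)\ra_g=i\int_{\zeta=0}V\Phi\,\cG[g],\qquad\text{ so that }\quad\la\cL_IB_y^{loc}\ra_g=\tilde c_y(g).
\]
By \eqref{Bern} and Theorem \ref{T-Wick},
\[
\Big\|\sum_y\chi_y*\big(\cL_IB_y^{loc}-\tilde c_y(F_\ell)\big)\Big\|_\omega\le M(\kappa\ell+\ell^{-c_*})/\kappa_0\le M\lambda^c.
\]

\smallskip
\noindent\emph{Step 3: forward scattering.} Consider one of the other blocks of $B_y$. Exchanging $p_3$ and $p_4$ if necessary, we may assume that $\delta\le\delta'$ and $\delta<\kappa_0$. Write
\[
b_y^{\delta,\delta'}=\sum_{u,u',x}g_{u,u'}(x)e^{i(p\cdot u+\xi\cdot x+\eta\cdot u')}.
\]
The factor $\max(\delta,\delta')=\delta'$ in \eqref{bblock} compensates for the weight $\delta'$ in \eqref{block}, so that
\begin{equation}\label{guu}
\sum_{u,u'}(1+|u|+|u'|)\|g_{u,u'}\|_{\ell^1}\le M\la y\ra^m.
\end{equation}
The monomial corresponding to $(u,x,u')$ is
\[
a^*_{x+u'-u}a_0^*a_{u'}a_x=\tau_x(a^*_{u'-u}a_0)\,O_{u'}-\mathbf 1_{x\in L\Z^d}\,a^*_{u'-u}a_{u'}.
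\]
The function $\hat g_{u,u'}$ is supported in $|\xi|\le C\kappa_0$. Since $\kappa_0\ge1/L$, \eqref{Bern} implies that $\sum_{x\in L\Z^d}|g_{u,u'}(x)|\le C\kappa_0\|g_{u,u'}\|_{\ell^1}$. Hence, up to an error $M\la y\ra^m\kappa_0\|\chi_y\|_{\ell^1}$, the operator $\chi_y*\cL_I\Op(b_y^{\delta,\delta'})$ equals
\[
\sum_{u,u'}\sum_{x,x'}\chi_y(x')g_{u,u'}(x-x')\Big(\tau_x\cL_I(a^*_{u'-u}a_0)\;\tau_{x'}O_{u'}+\tau_x(a^*_{u'-u}a_0)\;\tau_{x'}\cL_IO_{u'}\Big).
\]
Let $r:=\lceil\kappa_0^{-1/2}\rceil$. The weight has frequencies $O(\kappa_0)$ both in $x$ and in $x'$. By \eqref{Bern}, each of the four factors may be replaced by its image under $\Av_r$, with a relative error $O(\kappa_0r)$. By Lemma \ref{L-poly} (1), the factor containing $\cL_I$ may then be placed on the right, with a relative error $O(r^{-d})$. Finally \eqref{Qsmall} and \eqref{guu} give
\[
\|\chi_y*\cL_I\Op(b_y^{\delta,\delta'})\|_\omega\le M\lambda^c\la y\ra^m\|\chi_y\|_{\ell^1}.
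\]
Summing over $y$ and over the $O(\log^2L)$ blocks completes the proof of \eqref{FGR1}.
\end{proof}

We now fix $\gamma=\gamma(d)>0$ so small that, for $\hbar^\gamma\le\nu\le1$, the quantities in Proposition \ref{P-FGR} satisfy $M^2\lambda^c+M\sqrt\lambda\to0$ as $\hbar\to0$. The next result extends Corollary \ref{C-VA} down to macroscopic frequencies.

\begin{theorem}\label{T-VA}
Let $\hbar^\gamma\le\nu\le1$. For every initial unit vector, every $y\in\Z^d$ and all $1\le K_1\le K_2$,
\[
\sum_{K_1\le|k|\le K_2}\int_0^T\E\big\|W_\hbar[e^{2\pi ik\cdot X+ip\cdot y}]\,\Psi_\hbar(t)\big\|^2dt\le C\la y\ra^C\big(K_1^{-c}+(\hbar K_2)^c\big),
\]
where $k$ runs through $\Z^d\cap(-L/2,L/2]^d$.
\end{theorem}

\begin{proof}
The term of index $k$ equals $T\|O_y^\zeta\|_\omega^2$ with $\zeta=2\pi\hbar k$. The whole sum is at most $T$, so we may assume that $\hbar K_2$ is small. Let $\hbar\le\kappa\le\sqrt\lambda$ and $j\in\mathcal S_{2\kappa}$. We use \eqref{stat}, then \eqref{FGR2}, then \eqref{stat} again:
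\[
\begin{aligned}
\omega(\cL_0(n_j^*n_j))&=-2\lambda\re\omega(n_j^*Q)+O(\lambda^2)\\
&=-2\lambda^2\re\omega(Q^*B+n_j^*\cL_IB)+O(\lambda^2+M\lambda\kappa).
\end{aligned}
\]
By \eqref{FGR1} and Lemma \ref{L-coll}, $|\omega(Q^*B)|\le M^2\lambda^c$ and $\|\cL_IB\|_\omega\le C$. Hence
\[
\varrho(\kappa)/\kappa\le C\hbar/\kappa+M\lambda\le C(\hbar/\kappa+\kappa^{1/4}).
\]
We sum the estimate of Proposition \ref{P-VA} over dyadic shells, and we use Corollary \ref{C-VA} for $|\zeta|\ge\sqrt\lambda$.
\end{proof}

\section{Derivation of the Uehling--Uhlenbeck equation}\label{S-main}

\begin{theorem}\label{T-main}
Let $d\ge3$. There exists $\gamma>0$ with the following property. Let $w$ be real, even and rapidly decreasing on $\Z^d$, and let $\nu=\nu(\hbar)$ satisfy $\hbar^\gamma\le\nu\to0$ as $\hbar\to0$. Let $\Psi_\hbar^{in}$ be any family of unit vectors having a profile $f^{in}$, with $0\le f^{in}\le1$. Let $\Psi_\hbar(t)$ be defined by \eqref{dyn}, and let $f$ be the solution of \eqref{UU} with initial data $f^{in}$. Then, for each $T>0$ and each $\phi\in C^\infty(\T^d\times\BZ)$,
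\[
\sup_{0\le t\le T}\E\,\Big\|\Big(W_\hbar[\phi]-\iint\phi(X,p)f(t,X,p)\,dXdp\Big)\Psi_\hbar(t)\Big\|^2\to0\quad\text{ as }\hbar\to0.
\]
\end{theorem}

In particular the expected Wigner function converges weakly to $f$, and its quantum and random fluctuations vanish.

\begin{proof}
Write $(\phi,F):=\iint\phi F\,dXdp$. We use the test functions
\[
\phi(t,X,p)=e^{2\pi ik\cdot(X-t\nabla\ep(p))}e^{ip\cdot y_0},\qquad k,y_0\in\Z^d.
\]
They solve the free transport equation, and for each $t$ they form an orthonormal basis of $L^2(\T^d\times\BZ)$. Fix one of them, and set
\[
n(t):=W_\hbar[\phi(t)]-(\phi(t),f(t)),\qquad h_\phi^\hbar(t):=\la n(t)^*n(t)\ra_t.
\]
The coefficients of a smooth function in this basis decay rapidly, uniformly on $[0,T]$, while $\|W_\hbar[\phi(t)]\|$ grows at most polynomially in $k$. It is therefore enough to prove that $h^\hbar_\phi\to0$ uniformly on $[0,T]$.

\smallskip
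\noindent\emph{Step 1: the evolution of $h_\phi^\hbar$.} One has $W_\hbar[\phi(t)]=n_j$ with $j=\phi(t,0,p)\psi(L\zeta-2\pi k)$, where $\psi$ is smooth, supported in the unit ball, and $\psi(0)=1$. Up to a constant factor, $j$ and $\partial_tj$ belong to $\mathcal S_\kappa$ with $\kappa=O(\hbar)$. Let $Q$ and $B$ be as in Proposition \ref{P-FGR}. Taylor's formula for $\ep(p+2\pi\hbar k)-\ep(p)$ gives
\[
W_\hbar[\partial_t\phi]+\tfrac i\hbar[N[\ep],W_\hbar[\phi]]=O(\hbar).
\]
By \eqref{slow} and the analogue of \eqref{carre}, the noise contributes $O(\nu\hbar)$ to $\cL_0(n^*n)$. Thus \eqref{gen} yields
\[
\frac d{dt}h_\phi^\hbar=2\re\big\la n^*\big(\lambda^{-1}Q-(\phi,\cC[f])\big)\big\ra_t+O(\nu+\hbar).
\]
On the other hand, by \eqref{gen} and \eqref{FGR2},
\[
\frac d{dt}\lambda\la n^*B\ra_t=-\lambda^{-1}\la n^*Q\ra_t+\la Q^*B+n^*\cL_IB\ra_t+O(M\lambda).
\]
We add twice the real part of the second equality to the first, and integrate in time. All the operators $\chi_y*A$ have the single Fourier component $\zeta=2\pi\hbar k$, so that
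\begin{equation}\label{mode}
\int_0^T\la(\chi_y*A)^*(\chi_y*A)\ra_t\,dt\le T\sup_{t,X}|\phi_y(t,X)|^2\,\|A^{2\pi\hbar k}\|^2_\omega.
\end{equation}
The coefficients $\phi_y$ decay rapidly in $y$. We apply \eqref{FGR1} to each of the symbols $e^{ip\cdot y}\psi(L\zeta-2\pi k)$, and then Lemma \ref{L-coll}. Since $h_\phi^\hbar(0)\to0$, we obtain, uniformly on $[0,T]$,
\begin{equation}\label{evol}
h^\hbar_\phi(t)=2\re\int_0^t\Big\la n^*\Big(\sum_y\chi_y*c_y(F_\ell)-(\phi,\cC[f])\Big)\Big\ra_{t'}dt'+o(1).
\end{equation}

\smallskip
\noindent\emph{Step 2: from small boxes to macroscopic averages.} Tile $\Lambda$ with disjoint boxes of side $\ell$, leaving out a fraction $O(\ell/L)$ of the sites. Define $F(X,p)$ on each box as the corresponding translate of $F_\ell(p)$, and as $0$ elsewhere. All these projections commute. Their joint law in the state $\la\cdot\ra_t$ is a probability measure $\pi^\hbar_t$ on
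\[
\mathcal K:=\{F\in L^\infty(\T^d\times\BZ)\,:\,0\le F\le1\},
\]
which is compact and metrizable for the weak-$*$ topology. By \eqref{box},
\begin{equation}\label{classical}
\|W_\hbar[\phi']-(\phi',F)\|\to0,
\end{equation}
uniformly for $\phi'$ in bounded sets of $C^\infty(\T^d\times\BZ)$.

Let $\mathcal F_K$ be the Fej\'er kernel of order $K$ on $\T^d$, and let $F^K$ be the convolution in $X$ of $F$ with $\mathcal F_K$. Velocity averaging implies that
\begin{equation}\label{macro}
\lim_{K\to\infty}\limsup_{\hbar\to0}\big\|\Av_\ell O_y-W_\hbar[\mathcal F_K(X)e^{ip\cdot y}]\big\|_\omega=0.
\end{equation}
Indeed, consider the corresponding multiplier in \eqref{Planch}. It is $O(K_1/K+K_1\ell\hbar)$ for $|\zeta|\le2\pi\hbar K_1$, and it is $O(\ell^{-1/2})$ for $|\zeta|\ge\ell^{-1/2}$ if $\hbar$ is small. The frequencies in between are controlled by Theorem \ref{T-VA}. Taking $K_1=\sqrt K$ proves \eqref{macro}.

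By Lemma \ref{L-coll} and the Stone--Weierstrass theorem, $c_y$ is a uniform limit on $\mathcal B$ of polynomials in finitely many Fourier coefficients of $g$. In such a polynomial we may replace $F_\ell$ by $F^K(0,\cdot)$ one factor at a time, by \eqref{box}, \eqref{macro}, \eqref{classical} and Lemma \ref{L-poly} (1). The same holds after any translation. Using \eqref{mode}, we transform \eqref{evol} into
\begin{equation}\label{evol2}
h_\phi^\hbar(t)=2\re\int_0^t\!\!\int_{\mathcal K}\overline{(\phi,F-f)}\,(\phi,\cC[F^K]-\cC[f])\,\pi^\hbar_{t'}(dF)\,dt'+r_{\hbar,K}(t),
\end{equation}
where $\lim_{K\to\infty}\limsup_{\hbar\to0}\sup_t|r_{\hbar,K}(t)|=0$.

\smallskip
\noindent\emph{Step 3: conclusion.} From any sequence $\hbar\to0$, extract a subsequence along which $\pi_t^\hbar(dF)dt$ converges weakly to $\pi_t(dF)dt$. By Lemma \ref{L-coll}, the integrand in \eqref{evol2} is continuous on $[0,T]\times\mathcal K$. We let $\hbar\to0$, and then $K\to\infty$ with the help of \eqref{Lip}. This shows that $h^\hbar_\phi$ converges uniformly to
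\[
h_\phi(t):=2\re\int_0^t\!\!\int_{\mathcal K}\overline{(\phi,F-f)}\,(\phi,\cC[F]-\cC[f])\,\pi_{t'}(dF)\,dt'.
\]
By \eqref{classical}, one also has $h_\phi(t)=\int_{\mathcal K}|(\phi,F-f)|^2\pi_t(dF)$ for a.e.\ $t$. We sum over the orthonormal basis and use \eqref{Lip}:
\[
\int_{\mathcal K}\|F-f(t)\|^2_{L^2}\,\pi_t(dF)\le C\int_0^t\!\!\int_{\mathcal K}\|F-f(t')\|^2_{L^2}\,\pi_{t'}(dF)\,dt'\quad\text{ for a.e. }t.
\]
By Gronwall's lemma both sides vanish. Hence $h_\phi=0$, which concludes the proof.
\end{proof}

\begin{remark}
Every measurable $0\le f^{in}\le1$ is the profile of a family of Slater determinants, with $N$ particles where $\hbar^dN\to\iint f^{in}$. Indeed, $f^{in}$ is a weak-$*$ limit of functions with values in $\{0,1\}$ which are constant on the phase space cells used in Step 2. By \eqref{classical}, it suffices to occupy the corresponding plane waves in the boxes. Theorem \ref{T-main} also holds for mixed initial states, with the same proof.
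\end{remark}

\begin{remark}\label{R-rev}
Theorem \ref{T-main} is false for $\nu=0$, unless $\cC$ vanishes identically. Complex conjugation in the position basis commutes with $N[\ep]+\lambda H_I$, and changes $p$ into $-p$ in the profile. If the statement were true, we could apply it to the initial states $\overline{\Psi_\hbar(T)}$, and $f(T-t,X,-p)$ would solve \eqref{UU}. But this function solves \eqref{UU} with $\cC$ replaced by $-\cC$. Hence $\cC[f^{in}]$ would vanish for every $f^{in}$.
\end{remark}

\begin{remark}
The choice of a Cauchy process matters in Proposition \ref{P-FGR}. Its damping rate $\nu|\Delta e|$ vanishes at forward scattering to exactly the same order as $\Delta\varphi_y$, so that the corrector loses only powers of $\log L$ and of $\nu$. For a Brownian noise this rate would be $\nu|\Delta e|^2$, and our proof does not cover that case. We have also used the boundedness of the momentum space throughout, and we make no claim about fermions in the continuum.
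\end{remark}

\begin{thebibliography}{99}\small

\bibitem{Ag} V.~I. Agoshkov. Spaces of functions with differential-difference characteristics and the smoothness of solutions of the transport equation. \emph{Dokl. Akad. Nauk SSSR}, 276, 1984.

\bibitem{BCEP} D.~Benedetto, F.~Castella, R.~Esposito, and M.~Pulvirenti. On the weak-coupling limit for bosons and fermions. \emph{Math. Models Methods Appl. Sci.}, 15, 2005.

\bibitem{Ch} M.~R. Christiansen. Hilbert--Schmidt estimates for fermionic 2-body operators. \emph{Comm. Math. Phys.}, 405, 2024.

\bibitem{DH} Y.~Deng and Z.~Hani. Full derivation of the wave kinetic equation. \emph{Invent. Math.}, 233, 2023.

\bibitem{DHM} Y.~Deng, Z.~Hani, and X.~Ma. Long time derivation of the Boltzmann equation from hard sphere dynamics. arXiv:2408.07818.

\bibitem{DPL} R.~J. DiPerna and P.-L. Lions. On the Cauchy problem for Boltzmann equations: global existence and weak stability. \emph{Ann. of Math.}, 130, 1989.

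\bibitem{Do} J.~Dolbeault. Kinetic models and quantum effects: a modified Boltzmann equation for Fermi--Dirac particles. \emph{Arch. Rational Mech. Anal.}, 127, 1994.

\bibitem{ESY} L.~Erd\H os, M.~Salmhofer, and H.-T. Yau. On the quantum Boltzmann equation. \emph{J. Stat. Phys.}, 116, 2004.

\bibitem{GLPS} F.~Golse, P.-L. Lions, B.~Perthame, and R.~Sentis. Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.}, 76, 1988.

\bibitem{GMM} F.~Golse, N.~J. Mauser, and J.~M\"oller. Velocity averaging lemmas: classical, quantum and semi-classical. arXiv:2512.01529.

\bibitem{GM} F.~Golse and J.~M\"oller. Quantum velocity averaging (or not\dots) in the semiclassical regime. arXiv:2503.09924.

\bibitem{GM2} F.~Golse and J.~M\"oller. Velocity averaging for the Wigner equation with electromagnetic fields. arXiv:2609.21885.

\bibitem{GPV} M.~Z. Guo, G.~C. Papanicolaou, and S.~R.~S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.}, 118, 1988.

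\bibitem{HKK} R.~Haag, R.~V. Kadison, and D.~Kastler. Asymptotic orbits in a free Fermi gas. \emph{Comm. Math. Phys.}, 33, 1973.

\bibitem{HRST} A.~Hannani, M.~Rosenzweig, G.~Staffilani, and M.-B. Tran. On the wave turbulence theory for a stochastic KdV type equation: generalization for the inhomogeneous kinetic limit. Preprint, 2022.

\bibitem{HO} M.~B. Hastings and R.~O'Donnell. Optimizing strongly interacting fermionic Hamiltonians. In \emph{Proc. 54th ACM Symposium on Theory of Computing}, 2022.

\bibitem{HL} T.~G. Ho and L.~J. Landau. Fermi gas on a lattice in the van Hove limit. \emph{J. Stat. Phys.}, 87, 1997.

\bibitem{Hu} N.~M. Hugenholtz. Derivation of the Boltzmann equation for a Fermi gas. \emph{J. Stat. Phys.}, 32, 1983.

\bibitem{LR} O.~E. Lanford and D.~W. Robinson. Approach to equilibrium of free quantum systems. \emph{Comm. Math. Phys.}, 24, 1972.

\bibitem{LS} J.~Lukkarinen and H.~Spohn. Not to normal order: notes on the kinetic limit for weakly interacting quantum fluids. \emph{J. Stat. Phys.}, 134, 2009.

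\bibitem{No} L.~W. Nordheim. On the kinetic method in the new statistics and its application in the electron theory of conductivity. \emph{Proc. Roy. Soc. London A}, 119, 1928.

\bibitem{OVY} S.~Olla, S.~R.~S. Varadhan, and H.-T. Yau. Hydrodynamical limit for a Hamiltonian system with weak noise. \emph{Comm. Math. Phys.}, 155, 1993.

\bibitem{PSV} G.~C. Papanicolaou, D.~Stroock, and S.~R.~S. Varadhan. Martingale approach to some limit theorems. In \emph{Papers from the Duke Turbulence Conference}, 1977.

\bibitem{Re} F.~Rezakhanlou. Boltzmann--Grad limits for stochastic hard sphere models. \emph{Comm. Math. Phys.}, 248, 2004.

\bibitem{ST} G.~Staffilani and M.-B. Tran. On the wave turbulence theory for a stochastic KdV type equation. Preprint, 2021.

\bibitem{UU} E.~A. Uehling and G.~E. Uhlenbeck. Transport phenomena in Einstein--Bose and Fermi--Dirac gases. I. \emph{Phys. Rev.}, 43, 1933.

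\end{thebibliography}

\end{document}
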